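\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{RK}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Local obstructions to CCE fill-ins]{Local obstructions to conformally compact Einstein fill-ins on non-spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold of dimension $n\ge5$ with non-spin universal cover carries an open set of conformal classes that have no conformally compact Einstein fill-in of any topology. On a simply connected oriented boundary, these classes can be taken of positive Yamabe type. They have no orbifold fill-in either, and a singular fill-in must be singular on a set of positive $(n-4)$-dimensional measure. Similar results hold for four-manifolds with a $\CP^2$ summand. The obstruction comes from a regularity theorem that continues the collar of a fill-in across a set of dimension less than $n(n-2)/(n+2)$, regardless of the geometry and topology of the boundary near that set.
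\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}

Let $X$ be the interior of a compact connected manifold with boundary, of dimension $d=n+1\ge4$. A metric $g^+$ on $X$ is \emph{conformally compact Einstein} (CCE) if
\[
\operatorname{Ric}[g^+]=-n\,g^+
\]
and $\rho^2g^+$ extends to a $C^2$ metric on $\overline X$ for a boundary defining function $\rho$. The conformal class induced on $\p X$ is the \emph{conformal infinity}. We always assume that it has a smooth representative. We call $(X,g^+)$ a \emph{fill-in} of a closed connected conformal manifold $(M,[h])$ if $(M,[h])$ is one of the components of the conformal infinity.

The basic question of the subject is which conformal classes have a fill-in. Graham and Lee \cite{GL} filled all classes near the round sphere. Chang, Ge, Jin and Qing \cite{CGJQ} proved compactness theorems in all dimensions, with existence as their long-term aim, and deduced that the Graham--Lee metrics are the only fill-ins of these classes.

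For $d=4$ the passage from compactness to existence has now been made. Building on work of Anderson and of Chang--Ge \cite{CG}, Loren \cite{Lo} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ} showed that every class of positive Yamabe type on $S^3$ has a fill-in on the ball. Loren's theorem is equivariant for free orthogonal actions, so every positive class on a spherical space form has an orbifold fill-in.

There are two well-known obstructions. By Witten--Yau \cite{WY} and Cai--Galloway \cite{CaG}, a boundary component of non-negative Yamabe type is the whole boundary and carries the fundamental group of $X$. Gursky--Han \cite{GH} found positive classes on $S^{4k-1}$, $k\ge2$, with no fill-in on the ball, and Gursky--Han--Stolz \cite{GHS} extended their index argument to other spin fill-ins. These results leave room for the following higher-dimensional existence statement: a positive class on a connected oriented boundary has a fill-in, provided that the topology of $X$ is left free and orbifold singularities are allowed.

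We show that this fails in every dimension $d\ge5$. For $d\ge6$ it fails on every simply connected non-spin oriented boundary. We also show how singular a fill-in has to be. For this we use the following class of spaces, where
\[
\theta(q,r)=\frac{\vol B(q,r)}{\vol_{\HH^d}B(r)}.
\]

\begin{defi}\label{def}
Let $\eta\in(0,\frac12]$. A \emph{singular CCE space with gap $\eta$} is a proper geodesic metric space $X$, together with a compact nowhere dense subset $\cS$, such that the following hold.
\begin{enumerate}
\item $X\setminus\cS$ is a smooth $d$-manifold with a metric $g^+$ that induces the distance and satisfies $\operatorname{Ric}[g^+]=-ng^+$. Any two of its points are joined by a minimizing geodesic that avoids $\cS$.
\item Outside a compact set, $g^+$ is conformally compact with smooth conformal infinity.
\item For the Riemannian volume of $X\setminus\cS$, the ratio $\theta(q,r)$ is non-increasing in $r$ for every $q\in X$, and $\theta(q,r)\le1-\eta$ for $q\in\cS$.
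\end{enumerate}
\end{defi}

CCE manifolds are the case $\cS=\emptyset$. CCE orbifolds with compact singular set satisfy the definition with $\eta=\frac12$, by \cite{Bo}.

\begin{theo}\label{main}
Let $\eta\in(0,\frac12]$, and let $M$ be a closed connected $n$-manifold such that either
\begin{enumerate}
\item[(i)] $n\ge5$ and the universal cover of $M$ is not spin, or
\item[(ii)] $n=4$ and $M=\CP^2\#M'$.
\end{enumerate}
Then there is a non-empty $C^2$-open set $\mathcal U$ of smooth metrics on $M$ such that, for every $h\in\mathcal U$,
\begin{enumerate}
\item $(M,[h])$ has no fill-in by a CCE manifold or a CCE orbifold;
\item every singular fill-in of $(M,[h])$ with gap $\eta$ satisfies $\mathcal H^{n-4}(\cS)>0$.
\end{enumerate}
The set $\mathcal U$ can be chosen to consist of metrics of positive scalar curvature if, in case (i), $M$ is a simply connected oriented boundary, or if, in case (ii), $M'$ admits positive scalar curvature.
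\end{theo}

In case (i), the metric only has to be prescribed in a neighborhood of one embedded $2$-sphere. The theorem follows from a local regularity statement, for which we fix the following data:
\begin{itemize}
\item a closed connected manifold $(F,k_F)$ of positive scalar curvature;
\item a closed connected manifold $(B,k_B)$ of dimension $l\ge0$, and a point $s\in B$;
\item two closed submanifolds $\Lambda_1,\Lambda_2$ of $F$, possibly empty.
\end{itemize}
Put
\[
N=F\times B,\qquad \Lambda=(\Lambda_1\times B)\cup(\Lambda_2\times\{s\}).
\]
We assume that $n=\dim N\ge3$ and that
\begin{equation}\label{dim}
\dim\Lambda<\frac{n(n-2)}{n+2}.
\end{equation}
For $L\ge1$, let
\[
k_L=k_F+L^2k_B,\qquad \Omega_L=\{z\in N:\dist_{k_L}(z,\Lambda)>1/L\}.
\]

\begin{theo}\label{local}
Given these data and $\eta$, there is $L_0$ with the following property. Let $L\ge L_0$, and let $X$ be a singular CCE space with gap $\eta$. Suppose that there are a representative $h$ of its conformal infinity and an embedding $\iota:\Omega_L\to\p X$ with
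\[
\|\iota^*h-k_L\|_{C^2(\Omega_L,k_L)}\le1/L .
\]
Then $X$ contains a compact domain $W$, bounded by a smooth hypersurface in $X\setminus\cS$ diffeomorphic to $F\times B$, such that the projection $\p W\to B$ extends to a Lipschitz map $W\to B$.
\end{theo}

Nothing is assumed about $\p X\setminus\iota(\Omega_L)$. Thus $X$ contains a copy of the whole closed manifold $N$, even though $N$ need not be part of $\p X$. When $X$ is a manifold, a regular fibre of $W\to B$ is a compact manifold with boundary $F$. We obtain a contradiction by taking $F=\CP^2$.

\begin{RK}
This paper does not settle the existence problem. Theorem \ref{main} says nothing about spin boundaries. In particular, we do not decide whether every conformal class on $S^n$, $3\le n\le7$, has a fill-in of some topology. The constant $L_0$ comes from a compactness argument and is not explicit.
\end{RK}

\begin{RK}
Our main tool is the boundary function obtained by renormalizing the distance from an interior point. It was introduced by Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. Its combination with the sharp Sobolev inequality is the basis of the Liouville theorems in \cite{CG,Lo,MWYZ}; see also \cite{CG2}. Lemma \ref{visual} is a version of these arguments. The cut-off argument behind \eqref{dim} is classical \cite{HP}, and the use of a barycenter to extract topology from concentrating functions follows \cite{BC}. What we add is the construction of the hypersurface across $\Lambda$ and of the domain $W$, with no compactness assumption on the fill-ins.
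\end{RK}

Section \ref{S2} contains the facts we need about the boundary functions and about subsolutions of the Yamabe equation. The collar across $\Lambda$ is built in Section \ref{S3}. In Section \ref{S4} we construct $W$ and prove Theorem \ref{local}. Theorem \ref{main} is proved in Section \ref{S5}, and Section \ref{S6} gives examples.

\section{Preliminaries}\label{S2}

We write
\[
p=\frac{2n}{n-2},\qquad a=\frac{4(n-1)}{n-2},\qquad \omega=\vol(S^n).
\]
A \emph{subsolution} on a Riemannian $n$-manifold is a function $u\ge0$ in $L^p_{loc}$ such that
\begin{equation}\label{sub}
-a\Delta u+Ru\le n(n-1)u^{p-1}
\end{equation}
in the sense of distributions. Its \emph{mass} is $\int u^p$. For a point $z$ and $\lambda>0$, the \emph{bubble} with parameter $(z,\lambda)$ is
\[
U_{z,\lambda}=\Big(\frac{2\lambda}{\lambda^2+\dist(z,\cdot)^2}\Big)^{\frac{n-2}2}.
\]
On $\R^n$, every bubble has mass $\omega$, and the parameters form the upper half-space $\HH^d$. The function $-\frac2{n-2}\log U_{z,\lambda}(\xi)$ of the parameter is a Busemann function for the ideal point $\xi$.

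\subsection{Basic properties of the boundary functions}

Let $X$ be as in Definition \ref{def}, and let $h$ be a smooth representative of its conformal infinity. By \cite{CDLS,G}, there is a collar in which
\[
g^+=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2A_h+O(x^3),
\]
where $A_h$ is the Schouten tensor and the expansion may be differentiated. The function $t=-\log x$ has unit gradient and satisfies
\begin{equation}\label{collar}
\nabla^2t=(1+O(x^2))(g^+-dt^2),\qquad
\Delta t=n+\frac{R_h}{2(n-1)}x^2+O(x^3).
\end{equation}
For $q\in X$ and $z\in\p X$, define
\[
b_q(z)=\lim_{x\to0}\big(\dist(q,(x,z))+\log x\big),\qquad
w_q=2e^{-b_q},\qquad u_q=w_q^{\frac{n-2}2}.
\]
The expression in parentheses is non-decreasing in $x$, by the triangle inequality.

\begin{lemm}\label{visual}
The function $u_q$ is positive and continuous, and it has the following properties.
\begin{enumerate}
\item $|\log w_q-\log w_{q'}|\le\dist(q,q')$. Given $q$, $z$ and $r>0$, there is $q'$ with $\dist(q,q')=r$ and $w_{q'}(z)=e^rw_q(z)$.
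\item $u_q$ is a subsolution on $(\p X,h)$.
\item $\int_{\p X}u_q^p\le\omega\,\theta(q,r)\le\omega$ for every $r>0$.
\item If $q=(x,z)$ and $x\to0$, then $\|u_q-U_{z,x}\|_{L^p(\p X)}\to0$, uniformly in $z$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first show that the limit defining $b_q$ is uniform. Take a collar that does not contain $q$, and a minimizing geodesic from $q$ to $(x',z)$. Once the geodesic has entered the collar, the derivative $\tau$ of $t$ along it satisfies $\tau\ge0$ and $\tau'\ge\frac12(1-\tau^2)$, by \eqref{collar}. Hence $1-\tau$ decays exponentially in arc length. It follows that the geodesic crosses each level $x>x'$ within distance $Cx^{1/4}$ of $(x,z)$. Therefore
\[
\dist(q,(x',z))+\log x'\ge\dist(q,(x,z))+\log x-Cx^{1/4}.
\]
So the limit is uniform, and $b_q$ is finite and continuous.

Under the change $h\mapsto e^{2\varphi}h$, the point with new coordinates $(x,z)$ lies within distance $O(x)$ of the point with old coordinates $(e^{-\varphi(z)}x,z)$. Hence the metric $w_q^2h$ does not depend on the representative.

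(1) The inequality is the triangle inequality. For the second assertion, take the point at distance $r$ from $q$ on a minimizing segment to $(x,z)$, and pass to a limit as $x\to0$.

(2) By (1), we may assume that $q\notin\cS$. Let a smooth positive function $\psi$ touch $u_q$ strictly from above at $z_0$, and use the representative $\hat h=\psi^{4/(n-2)}h$. The corresponding function $\hat b_q$ has a strict local minimum at $z_0$, with value $\log2$. So $z\mapsto\dist(q,(x,z))$ has local minima at points $z_x\to z_0$, with values $r_x=\log(2/x)+o(1)$.

Apply the second variation formula along a minimizing geodesic from $q$ to $(x,z_x)$ that avoids $\cS$. It shows that the mean curvature of the level set at $(x,z_x)$ is at most
\[
n\coth r_x=n+\tfrac n2x^2+o(x^2).
\]
By \eqref{collar}, $R_{\hat h}(z_0)\le n(n-1)$. This is \eqref{sub} for $\psi$ at $z_0$. Thus \eqref{sub} holds in the viscosity sense, and therefore in the sense of distributions \cite{I}.

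(3) In the collar, $B(q,r)$ contains the region $x\ge(1+o(1))e^{b_q(z)-r}$ as $r\to\infty$. This region has volume
\[
(1+o(1))\,\frac{e^{nr}}{n}\int e^{-nb_q}.
\]
The hyperbolic ball has volume $(1+o(1))\,\omega e^{nr}/(n2^n)$. Now use the monotonicity of $\theta$.

(4) Rescale the collar coordinates by $x^{-1}$ around $z$. The metric converges on compact sets to that of $\HH^d$. For fixed $\sigma>0$,
\[
b_q(z')\le\dist(q,(\sigma x,z'))+\log(\sigma x).
\]
Let $x\to0$ and then $\sigma\to0$. We find that the lower limit of the rescaled functions $u_q$ is at least $U_{0,1}$ at every point of $\R^n$. Since $U_{0,1}$ already has mass $\omega$, property (3) gives convergence in $L^p$.
\end{proof}

\subsection{Elliptic estimates for subsolutions}

\begin{lemm}\label{remove}
Let $S$ be a finite union of properly embedded submanifolds, each of dimension at most $k<n(n-2)/(n+2)$. Let $u\ge0$ be locally in $L^p$ on the whole manifold, and a subsolution away from $S$. Then $u$ is a subsolution everywhere. Moreover, every subsolution lies in $L^\infty_{loc}\cap H^1_{loc}$.
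\end{lemm}

\begin{proof}
Multiply a test function by a cut-off that vanishes on the $r$-neighborhood of $S$. By H\"older's inequality, the terms containing derivatives of the cut-off are bounded by
\[
Cr^{-2}\,r^{(n-k)(n+2)/(2n)}.
\]
The exponent is positive, so these terms tend to zero as $r\to0$. This proves the first assertion.

The second is the argument of Brezis and Kato \cite{BK}. Put
\[
V=n(n-1)u^{p-2}+|R|\in L^{n/2}_{loc}.
\]
Let $G$ be the Dirichlet Green operator of $-a\Delta$ on a small ball, and let $\chi$ be a cut-off supported in that ball. Then
\[
\chi u\le G(V\chi u)+|Gf|,\qquad
f=a\big(u\Delta\chi-2\operatorname{div}(u\nabla\chi)\big),
\]
and $Gf\in L^{p_1}$ for some $p_1>p$. If the ball is small enough, the operator $v\mapsto G(Vv)$ has norm at most $\frac12$ on both $L^p$ and $L^{p_1}$. Iterating the inequality gives $\chi u\in L^{p_1}$. So $V$ is locally integrable to a power greater than $n/2$, and the usual bootstrap gives $u\in L^\infty_{loc}$. Caccioppoli's inequality then gives $u\in H^1_{loc}$.
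\end{proof}

\begin{lemm}\label{euclid}
A non-zero subsolution on $\R^n$ has mass at least $\omega$. Equality holds only for a bubble.
\end{lemm}

\begin{proof}
Suppose that the mass is finite. Test \eqref{sub} against $\chi^2u$, where $\chi$ is a cut-off at radius $r\to\infty$. The error $\int|\nabla\chi|^2u^2$ tends to zero by H\"older's inequality, so
\[
a\int|\nabla u|^2\le n(n-1)\int u^p.
\]
The sharp Sobolev inequality \cite{T} states that
\[
a\int|\nabla u|^2\ge n(n-1)\,\omega^{2/n}\Big(\int u^p\Big)^{2/p},
\]
with equality only for multiples of bubbles. The lemma follows.
\end{proof}

\begin{lemm}\label{conc}
Consider a family of metrics that are uniformly positive and uniformly $C^2$-bounded in coordinate balls of a fixed radius. For each $\gamma>0$ there is $A$ with the following property. A subsolution on such a ball $B(z,r)$, $r\le1$, of mass at most $\omega-\gamma$ satisfies
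\[
u\le Ar^{-\frac{n-2}2}\qquad\text{on }B(z,r/2).
\]
\end{lemm}

\begin{proof}
Suppose not. For a sequence of counterexamples, choose points at which
\[
\big(\tfrac34r-\dist(z,\cdot)\big)_+^{\frac{n-2}2}\,u
\]
attains at least half of its essential supremum. Rescale so that the value of $u$ at these points is $1$. We obtain uniformly bounded subsolutions on balls that exhaust $\R^n$. By the local maximum principle \cite[Theorem 8.17]{GT}, their limit is not zero. Its mass is at most $\omega-\gamma$, which contradicts Lemma \ref{euclid}.
\end{proof}

For $\alpha=(z,\lambda)$ with $\lambda\le1$, set
\[
m(u;\alpha)=\lambda^{-\frac{n+2}2}\int_{B(z,\lambda)}u .
\]
On the spaces considered below, H\"older's inequality gives
\begin{equation}\label{holder}
|m(u;\alpha)|\le C\|u\|_{L^p},
\end{equation}
with $C$ independent of $\alpha$ and $L$.

\begin{lemm}\label{gap}
There are $m_0\in(0,\omega]$ and $c_0>0$ such that every non-zero subsolution $u$ on $F\times\R^l$ of mass at most $\omega$ satisfies
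\[
\int u^p\ge m_0,\qquad \sup_\alpha m(u;\alpha)\ge c_0 .
\]
\end{lemm}

\begin{proof}
By Lemmas \ref{remove} and \ref{conc}, $A=\operatorname{ess\,sup}u$ is finite. As in Lemma \ref{euclid},
\[
\int\big(a|\nabla u|^2+Ru^2\big)\le n(n-1)\int u^p .
\]
Here $R\ge\min R_F>0$. So the Sobolev inequality on $F\times\R^l$ gives the first bound. The same inequality shows that
\[
n(n-1)A^{p-2}\ge\min R_F .
\]
Take $\lambda=\kappa A^{-2/(n-2)}$, where $\kappa$ is a small constant depending only on $F$ and $l$. Choose $z$ so that the essential supremum of $u$ on $B(z,\lambda/2)$ exceeds $A/2$. The local maximum principle gives
\[
A\le C\lambda^{-n}\int_{B(z,\lambda)}u,
\]
which is the second bound.
\end{proof}

\subsection{A result in Riemannian geometry}

We use the following consequence of Anderson's harmonic radius estimate \cite[\S3]{A} and of the equality case in volume comparison.

\begin{lemm}\label{anderson}
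Let $(X_j,q_j)$ be pointed $d$-manifolds with $\operatorname{Ric}=-ng$. Suppose that, for each $r$, the balls $B(q_j,r)$ are relatively compact for large $j$. Suppose also that, for each $r$, $\theta(q,r)\to1$ uniformly for $q$ at bounded distance from $q_j$. Then $(X_j,q_j)$ converges smoothly to $\HH^d$.
\end{lemm}

\section{Boundary regularity across $\Lambda$}\label{S3}

To prove Theorem \ref{local}, it suffices to take a sequence $L_j\to\infty$ and spaces $X_j$ satisfying its hypotheses, and to construct $W$ for all large $j$. Put
\[
\eps_j=1/L_j,\qquad N_j=(N,k_{L_j}),\qquad \Omega_j=\Omega_{L_j}.
\]
We regard $\Omega_j$ as a subset of $\p X_j$. For $q\in X_j$, we restrict $u_q$ to $\Omega_j$ and extend it by zero to $N_j$. From now on, balls, bubbles and the norm $\|\cdot\|=\|\cdot\|_{L^p}$ refer to $N_j$. Lemma \ref{visual}(3) becomes
\begin{equation}\label{mass}
\|u_q\|^p\le(1+C\eps_j)\,\omega\,\theta(q,r).
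\end{equation}

Let $H_j=N_j\times(0,1]$, with the metric $\lambda^{-2}(d\lambda^2+k_{L_j})$. We call a sequence $\alpha_j=(z_j,\lambda_j)\in H_j$ \emph{admissible} if
\[
\lambda_j\to0,\qquad \frac{\lambda_j+\dist(z_j,\Lambda)}{\eps_j}\to\infty .
\]
A sequence at bounded distance from an admissible one is admissible. Along an admissible sequence, $(H_j,\alpha_j)$ converges smoothly to the upper half-space $\HH^d$.

\begin{lemm}\label{limits}
Let $q_j\in X_j$. Suppose that either
\begin{enumerate}
\item[(I)] $(z_j,\lambda_j)$ is admissible, or
\item[(II)] $\lambda_j=1$ for all $j$.
\end{enumerate}
Consider the functions $v_j=\lambda_j^{(n-2)/2}u_{q_j}$ on the pointed manifolds $(N,\lambda_j^{-2}k_{L_j},z_j)$. A subsequence converges almost everywhere and in $L^1_{loc}$ to a subsolution $v$ of mass at most $\omega$. It is defined on $\R^n$ in case (I), and on $F\times\R^l$ in case (II).
\end{lemm}

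\begin{proof}
Pass to a subsequence along which the rescaled sets $\Lambda$ converge to a set $\Lambda_\infty$. This set is a union of at most two submanifolds, and it satisfies \eqref{dim}. In both cases, every compact set disjoint from $\Lambda_\infty$ lies in the rescaled $\Omega_j$ for large $j$.

On such compact sets, \eqref{mass} and Caccioppoli's inequality bound $v_j$ in $H^1$. The set $\Lambda_\infty$ is null, and $v_j$ is bounded in $L^p$. So a subsequence converges almost everywhere and in $L^r_{loc}$ for every $r<p$, in particular for $r=p-1$. The limit is a subsolution away from $\Lambda_\infty$, and Lemma \ref{remove} applies.
\end{proof}

\begin{lemm}\label{hyp}
Let $\alpha_j$ be admissible, and let $q_j\in X_j$ satisfy $\liminf m(u_{q_j};\alpha_j)>0$. Along a subsequence, each ball of fixed radius about $q_j$ is eventually free of singular points, and $(X_j,q_j)$ converges smoothly to $\HH^d$.

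This limit can be identified isometrically with the limit of $(H_j,\alpha_j)$ in such a way that
\begin{equation}\label{ident}
\|u_{q'_j}-U_{\alpha'_j}\|\to0
\end{equation}
whenever $q_j'\in X_j$ and $\alpha'_j\in H_j$ converge to the same point.
\end{lemm}

\begin{proof}
The limit $v$ given by Lemma \ref{limits} is not zero. By Lemma \ref{euclid}, it is a bubble. It carries all the mass allowed by \eqref{mass}. Hence the convergence holds in $L^p$, no mass remains elsewhere on $N_j$, and $\theta(q_j,r)\to1$ for every $r$.

By Lemma \ref{visual}(1), the same reasoning applies to every sequence at bounded distance from $q_j$. Such points are eventually regular, by Definition \ref{def}(3). So Lemma \ref{anderson} gives a smooth limit $(Z,o)$ isometric to $\HH^d$.

By a diagonal argument and Lemma \ref{visual}(1), each $y\in Z$ determines a limiting bubble. Let $\beta(y)\in\HH^d$ be its parameter. The distance between two points of $\HH^d$ is the supremum of the differences of their Busemann functions. Hence $\beta$ is $1$-Lipschitz. It remains to prove that $\beta$ is an isometry.

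Fix $r>0$ and a point $\xi\in\R^n\setminus\Lambda_\infty$ at which $v_j(\xi)\to v(\xi)$. By Lemma \ref{visual}(1), there are points $q'_j$ at distance $r$ from $q_j$ whose rescaled functions satisfy
\[
v'_j(\xi)=e^{r(n-2)/2}\,v_j(\xi).
\]
Along a subsequence, $q'_j\to y$, and $v'_j$ converges in $L^p$ to $v'=U_{\beta(y)}$.

The functions $v'_j$ have small mass near $\xi$. So, by Lemma \ref{conc}, they are uniformly bounded near $\xi$, and $\Delta v'_j\ge-C$ there. Apply the local maximum principle to
\[
\Big(v'_j-\sup_{B(\xi,\sigma)}v'\Big)_+ .
\]
Letting $j\to\infty$ and then $\sigma\to0$, we get $\limsup v'_j(\xi)\le v'(\xi)$. Therefore
\[
v'(\xi)\ge e^{r(n-2)/2}v(\xi).
\]
Since $\dist(\beta(o),\beta(y))\le r$, the point $\beta(y)$ lies at distance $r$ from $\beta(o)$ on the ray toward $\xi$.

This holds for every $r$ and almost every $\xi$. So $\beta$ maps each closed ball about $o$ onto the closed ball of the same radius about $\beta(o)$. A surjective $1$-Lipschitz map between isometric compact metric spaces is an isometry. Hence $\beta$ is an isometry.
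\end{proof}

We now assemble these local pictures. Let
\[
A_j=\big\{(z,\lambda)\in H_j:\ \lambda\le\eps_j^{1/8},\quad \lambda+\dist(z,\Lambda)\ge\eps_j^{1/2}\big\}.
\]
Every sequence $\alpha_j\in A_j$ is admissible. The set $A_j$ is path connected, since each of its points is joined vertically to $N\times\{\eps_j^{1/8}\}$.

Fix a small $\delta_0>0$ such that
\begin{itemize}
\item two bubbles on $\R^n$ at $L^p$-distance at most $3\delta_0$ have parameters at distance at most $\frac1{10}$;
\item for $\alpha\in A_j$ and $j$ large, $\|u-U_\alpha\|\le\delta_0$ implies a uniform positive lower bound for $m(u;\alpha)$.
\end{itemize}
The second requirement can be met because of \eqref{holder}. For $0<\delta\le\delta_0$, put
\[
S^\delta_j(\alpha)=\{q\in X_j:\|u_q-U_\alpha\|<\delta\}.
\]

\begin{lemm}\label{sheet}
Fix $\delta\in(0,\delta_0]$. For all large $j$ and all $\alpha\in A_j$, the set $S^\delta_j(\alpha)$ is non-empty and has diameter at most $\frac12$.
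\end{lemm}

\begin{proof}
Lemma \ref{hyp} and an argument by contradiction give the following statements for all large $j$.
\begin{enumerate}
\item[(a)] If $\alpha,\alpha'\in A_j$ are at distance at most $1$, then each point of $S_j^\delta(\alpha)$ lies within distance $2$ of a point of $S_j^\delta(\alpha')$.
\item[(b)] If $\alpha\in A_j$, then two points of $S_j^\delta(\alpha)$ at distance at most $10$ are at distance at most $\frac12$.
\end{enumerate}
By (b), being at distance at most $\frac12$ is an equivalence relation on $S_j^\delta(\alpha)$. By (a) and (b), the equivalence classes for nearby parameters are in bijection. So their number is constant on the connected set $A_j$.

To compute this number, fix a large $j$ and a point $z$ with $\dist(z,\Lambda)\ge\eps_j^{1/2}$. Take $\alpha=(z,\lambda)$ and let $\lambda\to0$. Bubbles concentrating at $z$, formed with the boundary metric of $X_j$ or with $k_{L_j}$, differ in norm by at most $C\eps_j+o(1)$. So, by Lemma \ref{visual}(4), the collar point $(\lambda,z)$ belongs to $S_j^\delta(\alpha)$ for small $\lambda$.

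On the other hand, the functions $u_q$ are uniformly bounded while $q$ stays in a compact subset of $X_j$. Hence the points of $S^\delta_j(\alpha)$ tend to $\p X_j$ as $\lambda\to0$. By Lemma \ref{visual}(4) and the choice of $\delta_0$, they eventually lie within distance $1$ of $(\lambda,z)$. So there is exactly one class.
\end{proof}

Set $\sigma_j=\eps_j^{1/4}$.

\begin{prop}\label{slab}
Fix $K>1$, and let $T_j=N\times[K^{-3}\sigma_j,K\sigma_j]$. For large $j$ there are smooth embeddings $\Phi_j$ of $T_j$ into the regular part of $X_j$, whose differentials are $o(1)$-close to isometries, with the following properties.
\begin{enumerate}
\item $\sup_{\alpha\in T_j}\|u_{\Phi_j(\alpha)}-U_\alpha\|\to0$.
\item If $\alpha_j\in T_j$ and $\|u_{q_j}-U_{\alpha_j}\|\to0$, then $\dist(q_j,\Phi_j(\alpha_j))\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{sheet}, there are $\delta_j\to0$ and maps $\phi_j:A_j\to X_j$ with $\phi_j(\alpha)\in S_j^{\delta_j}(\alpha)$. The defining condition is open in $\alpha$, so we may take $\phi_j$ to be Borel.

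Let $\alpha_j\in T_j$. Balls of fixed radius about $\alpha_j$ eventually lie in $A_j$. Apply Lemma \ref{hyp} at $\alpha_j$ and $\phi_j(\alpha_j)$. We claim that, under the resulting identification, $\phi_j$ converges locally uniformly to the identity of $\HH^d$.

Indeed, let $\alpha'_j$ and $q'_j$ converge to the same point. By \eqref{ident}, $q'_j\in S_j^{\delta_0}(\alpha'_j)$ for large $j$. By Lemma \ref{sheet}, it lies within distance $\frac12$ of $\phi_j(\alpha'_j)$. The two sequences have the same limiting bubble, so they have the same limit point. This proves the claim. The same argument proves (2) with $\phi_j$ in place of $\Phi_j$.

We smooth $\phi_j$ by the center of mass construction \cite{K}. Let $\chi\ge0$ be a smooth function supported in $[0,1)$ and equal to $1$ near $0$. For $\alpha$ near $T_j$, consider the function
\[
q\longmapsto\int_{H_j}\dist(q,\phi_j(\alpha'))^2\,\chi(\dist(\alpha,\alpha'))\,d\alpha'
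\]
on the unit ball about $\phi_j(\alpha)$. By the claim, it converges smoothly in $(\alpha,q)$ to the corresponding function on $\HH^d$. The limit has a non-degenerate minimum at $q=\alpha$. So, for large $j$, there is a unique minimum point $\Phi_j(\alpha)$, it depends smoothly on $\alpha$, and $\Phi_j$ converges locally in $C^1$ to the identity.

In particular, $\sup_{T_j}\dist(\Phi_j,\phi_j)\to0$. This gives (2), and it gives (1) by Lemma \ref{visual}(1).

Finally, suppose that $\Phi_j(\alpha_j)=\Phi_j(\alpha'_j)$. By (1), $\|U_{\alpha_j}-U_{\alpha'_j}\|\to0$, so $\dist(\alpha_j,\alpha'_j)\to0$. The local $C^1$ convergence then forces $\alpha_j=\alpha'_j$ for large $j$. Hence $\Phi_j$ is an embedding.
\end{proof}

\section{The interior region and the proof of Theorem \ref{local}}\label{S4}

The hypersurface
\[
\Sigma_j=\Phi_j(N\times\{\sigma_j\})
\]
is diffeomorphic to $N$. We must show that its inner side does not reach the uncontrolled part of $\p X_j$.

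Choose $c\in(0,c_0/3)$ so that, for all sufficiently small $\lambda$,
\begin{equation}\label{low}
m(U_{z,\lambda};(z,\lambda'))\ge4c\qquad\text{if }\lambda\le\lambda'\le2\lambda .
\end{equation}
The estimate $U_{z,\lambda}\le C\lambda^{(n-2)/2}\dist(z,\cdot)^{2-n}$ gives
\[
m(U_{z,\lambda};(z',\lambda'))\le C(\lambda/\lambda')^{\frac{n-2}2}.
\]
So we may fix $K\ge4$ such that
\begin{equation}\label{up}
m(U_{z,\lambda};(z',\lambda'))\le c/4\qquad\text{if }K\lambda\le\lambda'\le1 .
\end{equation}
We use this $K$ in Proposition \ref{slab}. Define
\begin{align*}
\mu_j(q)&=\max\{m(u_q;(z,\lambda)):z\in N,\ \sigma_j\le\lambda\le1\},\\
O_j&=\Phi_j\big(N\times(K^{-2}\sigma_j,\sigma_j)\big),\\
W_j&=\{q\in X_j:\mu_j(q)\ge c\}\setminus O_j .
\end{align*}
The function $\mu_j$ is continuous, by Lemma \ref{visual}(1).

\begin{lemm}\label{inner}
For large $j$, the set $W_j$ is a compact domain with boundary $\Sigma_j$, and $\mu_j>2c$ on $W_j$.
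\end{lemm}

\begin{proof}
For fixed $j$, Lemma \ref{visual}(4) shows that $u_q\to0$ in $L^1$ as $q\to\p X_j$. Hence $\{\mu_j\ge c\}$ is compact. Since $O_j$ is open, $W_j$ is compact.

Suppose that, along a subsequence, there are points $q_j\notin O_j$ with
\[
c\le\mu_j(q_j)\le2c .
\]
Let $\alpha_j=(z_j,\lambda_j)$ realize the maximum. After passing to a further subsequence, one of two cases occurs.

If $\lambda_j$ is bounded below, case (II) of Lemma \ref{limits} at $z_j$ gives a non-zero subsolution on $F\times\R^l$. By Lemma \ref{gap},
\[
\liminf\mu_j(q_j)\ge c_0>2c,
\]
which is impossible.

If $\lambda_j\to0$, then $\alpha_j$ is admissible, because $\lambda_j\ge\sigma_j$. Lemma \ref{hyp} gives parameters $\alpha'_j=(z'_j,\lambda'_j)$ with $\lambda_j'\to0$ and $\|u_{q_j}-U_{\alpha'_j}\|\to0$. By \eqref{holder}, \eqref{low} and \eqref{up}, the bounds on $\mu_j(q_j)$ force
\[
\sigma_j/K\le\lambda'_j\le\sigma_j/2 .
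\]
Proposition \ref{slab}(2) then places $q_j$ in $O_j$, which is again impossible. Thus $\mu_j>2c$ on $W_j$.

By Proposition \ref{slab}(1) and the same three estimates, we have
\begin{align*}
\mu_j&\ge3c&&\text{on }\Phi_j(N\times[\sigma_j,K\sigma_j]),\\
\mu_j&\le c/2&&\text{on }\Phi_j(N\times\{K^{-2}\sigma_j\}).
\end{align*}
So $W_j$ meets the closure of $O_j$ exactly in $\Sigma_j$. Since $\mu_j>2c$ on $W_j$, it follows that $W_j\setminus\Sigma_j$ is open. Near $\Sigma_j$, the set $W_j$ is the side $\lambda\ge\sigma_j$ of the embedded slab.
\end{proof}

The next lemma says that a boundary function cannot be substantial at two distant places.

\begin{lemm}\label{onebump}
There is $D$ such that the following holds for all large $j$ and all $q\in X_j$. If $\alpha=(z,\lambda)$ and $\alpha'=(z',\lambda')$ satisfy
\[
\lambda,\lambda'\in[\sigma_j,1],\qquad m(u_q;\alpha)\ge c,\qquad m(u_q;\alpha')\ge c,
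\]
then $\dist_{N_j}(z,z')\le D$.
\end{lemm}

\begin{proof}
Otherwise there are sequences $q_j$, $\alpha_j$, $\alpha'_j$ as in the statement with $\dist(z_j,z'_j)\to\infty$. At each of $\alpha_j$ and $\alpha_j'$, apply Lemma \ref{limits}: use case (I) if the scale tends to zero, and case (II) otherwise. Both limits are non-zero. They arise from disjoint regions, so the sum of their masses is at most $\omega$.

By Lemma \ref{euclid}, neither limit can be defined on $\R^n$. So both are defined on $F\times\R^l$.

Let $v$ be the limit at $z_j$. Choose $\xi\notin\Lambda_\infty$ with $u_{q_j}(\xi)\to v(\xi)>0$, and a small ball about $\xi$ whose closure avoids $\Lambda_\infty$. For $r>0$, Lemma \ref{visual}(1) gives points $\tilde q_j$ with
\[
u_{\tilde q_j}(\xi)=e^{r(n-2)/2}u_{q_j}(\xi),\qquad
u_{\tilde q_j}\ge e^{-r(n-2)/2}u_{q_j}\quad\text{everywhere}.
\]
Fix $r$ large, independently of $j$. By Lemma \ref{conc}, the mass of $u_{\tilde q_j}$ in the chosen ball is at least $\omega-m_0/2$ for large $j$.

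By the lower bound, the limit of $u_{\tilde q_j}$ at $z'_j$ is still non-zero. By Lemma \ref{gap}, it has mass at least $m_0$. Hence, along a subsequence,
\[
\liminf\|u_{\tilde q_j}\|^p\ge\omega+m_0/2 .
\]
This contradicts \eqref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $W=W_j$ with $j$ large. Embed $B$ in a Euclidean space, and let $y:H_j\to B$ be the projection. For $q\in W$, set
\[
P(q)=\frac{\int(m(u_q;\alpha)-c)_+\,y(\alpha)\,d\alpha}{\int(m(u_q;\alpha)-c)_+\,d\alpha},
\]
where both integrals are over $N\times[\sigma_j,1]$. The denominator is positive, by Lemma \ref{inner}. By Lemma \ref{visual}(1) and the compactness of $W$, the map $P$ is Lipschitz.

By Lemma \ref{onebump}, $P(q)$ is an average of points in a subset of $B$ of $k_B$-diameter at most $D/L_j$. So, for large $j$, it lies in a tubular neighborhood of $B$. Composing $P$ with the nearest point projection gives a Lipschitz map $\pi:W\to B$.

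Let $q=\Phi_j(\alpha)\in\Sigma_j$. By \eqref{low} and Proposition \ref{slab}(1), $m(u_q;\alpha)\ge3c$. Hence $\pi(q)$ is within $O(1/L_j)$ of $y(\alpha)$. So $\pi|_{\Sigma_j}$ is homotopic to the projection. After a modification in a collar of $\Sigma_j$, the map $\pi$ is Lipschitz and equals the projection near $\Sigma_j$.
\end{proof}

\begin{coro}\label{obstruction}
In the situation of Theorem \ref{local}, the following hold.
\begin{enumerate}
\item If $F$ does not bound a compact manifold, then $\mathcal H^l(\cS)>0$. In particular, $X$ is not a CCE manifold.
\item If $F$ and $B$ are oriented and $F$ has non-zero signature, then $X$ is not a CCE orbifold.
\end{enumerate}
\end{coro}

\begin{proof}
(1) Suppose that $\mathcal H^l(\cS)=0$. Since $\pi$ is Lipschitz, $\pi(\cS\cap W)$ is a compact null set in $B$. Choose a small closed ball in its complement. Over this ball, approximate $\pi$ by a smooth map, leaving it unchanged near $\p W$. The preimage of a regular value near the center of the ball is a compact smooth manifold with boundary $F$. This is a contradiction.

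(2) Suppose that $X$ is an orbifold. The set $\Omega_L$ is orientable, so it lifts to the boundary of the orientation cover of $X$. Theorem \ref{local} applies to this cover. We may therefore assume that $W$ is an oriented orbifold.

Give $W$ a metric that is a product near $\p W$ and restricts to a product metric on $F\times B$. Let $\mathcal L$ be its total Hirzebruch $L$-form. Take $\pi$ smooth, and let $\nu$ be a volume form on $B$ with integral $1$. The form $\mathcal L\wedge\pi^*\nu$ is closed. By Stokes' theorem and the signature theorem,
\[
0=\int_{F\times B}\mathcal L\wedge\pi^*\nu=\pm\operatorname{sign}(F).
\]
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S5}

Take $F=\CP^2$ with the Fubini--Study metric. It has signature $1$ and odd Euler characteristic, so both parts of Corollary \ref{obstruction} apply. We need to choose $B$ and $\Lambda$ so that the closure of $\Omega_L$ embeds in $M$.

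\subsection{The embedding}

In case (ii), let $B$ be a point, let $\Lambda_1$ be a point of $\CP^2$, and let $\Lambda_2$ be empty. Then \eqref{dim} holds, and $\overline{\Omega_L}$ embeds in $\CP^2\#M'$.

In case (i), let $B=S^l$ with $l=n-4$, and let $s_0$ be the antipode of $s$. In $\CP^2$, consider the points and lines
\[
e_0=[1:0:0],\qquad e_2=[0:0:1],\qquad \ell=\{z_2=0\},\qquad \ell'=\{z_0=0\}.
\]
We choose $\Lambda_1$, $\Lambda_2$ and a compact set $Q\subset N\setminus\Lambda$ as follows:
\[
\begin{array}{llll}
5\le n\le7:&\Lambda_1=\{e_2\},&\Lambda_2=\ell',&Q=(\ell\times\{s_0\})\cup(\{e_0\}\times S^l);\\[2pt]
n\ge8:&\Lambda_1=\{e_2\},&\Lambda_2=\CP^2,&Q=\ell\times\{s_0\}.
\end{array}
\]
For $n=5,6,7$, the dimension of $\Lambda$ is $2,2,3$, while the right side of \eqref{dim} is $\frac{15}7,3,\frac{35}9$. For $n\ge8$,
\[
\dim\Lambda=n-4<n-4+\frac8{n+2}=\frac{n(n-2)}{n+2}.
\]
So \eqref{dim} holds in every case. Also, $2\dim Q<n$ and $\dim Q\le n-3$.

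\begin{lemm}\label{embed}
For every $L$, there is a compact smooth regular neighborhood $V$ of $Q$ in $N$ that contains $\overline{\Omega_L}$ in its interior and embeds in $M$.
\end{lemm}

\begin{proof}
The universal cover of $M$ is not spin. So, by the Hurewicz theorem, there is a map $S^2\to M$ on which $w_2(M)$ is non-zero. Regard it as a map on $\ell\times\{s_0\}$. When $n\le7$, extend it to $Q$ by a constant on $\{e_0\}\times S^l$. Call the resulting map $f:Q\to M$.

Bundles of rank $n$ over $S^2$ are classified by $w_2$, and $w_2(N)$ is non-zero on $\ell\times\{s_0\}$. Moreover, $TN$ is trivial over $\{e_0\}\times S^l$. Hence
\[
TN|_Q\cong f^*TM .
\]
By the immersion theorem for open manifolds \cite{H}, an open regular neighborhood of $Q$ immerses in $M$. Since $2\dim Q<n$, a small perturbation makes the immersion injective on $Q$. It is then an embedding on a smaller compact regular neighborhood $V_0$.

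Let $\psi_t$ be the product of the flow
\[
[z_0:z_1:z_2]\mapsto[z_0:e^{-t}z_1:e^{-2t}z_2]
\]
with the flow on $S^l$ that runs from $s$ to $s_0$. It preserves $Q$. As $t\to\infty$, it moves compact subsets of
\[
(\CP^2\setminus\{e_2\})\times(S^l\setminus\{s\})
\]
uniformly toward $\ell\times\{s_0\}$. It moves compact subsets of
\[
(\CP^2\setminus\ell')\times S^l
\]
uniformly toward $\{e_0\}\times S^l$.

For $n\ge8$, the set $N\setminus\Lambda$ is the first of these two open sets. For $n\le7$, it is their union. So $\psi_t(\overline{\Omega_L})$ lies in the interior of $V_0$ for large $t$. Take $V=\psi_t^{-1}(V_0)$.
\end{proof}

Fix $L\ge L_0$. Transfer $k_L$ to $M$ on a neighborhood of $\overline{\Omega_L}$, and extend it to a smooth metric $h_0$ on $M$. Every metric in a sufficiently small $C^2$-neighborhood $\mathcal U$ of $h_0$ satisfies the hypothesis of Theorem \ref{local}. Assertions (1) and (2) of Theorem \ref{main} now follow from Corollary \ref{obstruction}.

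\subsection{Positive scalar curvature}

It remains to choose $h_0$ with positive scalar curvature, under the additional hypotheses. We use the theorem of Gromov--Lawson \cite{GrL} and Schoen--Yau \cite{SY}: surgery in codimension at least three preserves positive scalar curvature. In the construction of \cite{GrL}, the metric changes only in an arbitrarily small neighborhood of the surgery sphere.

In case (ii), we form the connected sum with $M'$ inside the ball $\CP^2\setminus\overline{\Omega_L}$.

In case (i), suppose that $M$ is a simply connected oriented boundary. Orient $M$ so that the embedding of $V$ preserves orientation, and put
\[
C=M\setminus\operatorname{int}V,\qquad C'=N\setminus\operatorname{int}V .
\]
Both $M$ and $N=\CP^2\times S^l$ are oriented boundaries. So there is an oriented cobordism from $C'$ to $C$ that is a product along $\p V$.

Since $Q$ has codimension at least three, general position shows that $C$ is simply connected and not spin. As in the proof of \cite[Theorem C]{GrL}, we can therefore modify the cobordism in its interior so that it becomes $2$-connected relative to $C$. It can then be built from $C$ with handles of index at least three. Reading these handles in the opposite direction, we see that $C$ is obtained from $C'$ by surgeries of codimension at least three in its interior.

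The metric $k_L$ has positive scalar curvature. Performing these surgeries gives a metric $h_0$ of positive scalar curvature on $M$ that equals $k_L$ on $V$. After shrinking $\mathcal U$, all its members have positive scalar curvature. This completes the proof of Theorem \ref{main}. \qed

\section{Examples and the size of the singular set}\label{S6}

Theorem \ref{main} applies, for every $n\ge5$, to the non-trivial $S^{n-2}$-bundle over $S^2$. This manifold is simply connected and bounds a disc bundle. The theorem also applies to $\CP^2\#\overline{\CP^2}$. So in every dimension $d\ge5$ there is a simply connected oriented boundary with an open set of positive conformal classes that have no manifold or orbifold fill-in. This is in contrast with the four-dimensional existence theorems of \cite{Lo,MWYZ}.

Taking $\Lambda=\emptyset$ in Corollary \ref{obstruction} gives explicit examples.

\begin{coro}
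Let $(B,k_B)$ be a closed connected oriented manifold, and let $k_{FS}$ be a Fubini--Study metric. For all sufficiently large $L$, the class of $k_{FS}+L^2k_B$ on $\CP^2\times B$ has no fill-in by a CCE manifold or orbifold.
\end{coro}

For $B=S^2$, these are homogeneous K\"ahler metrics with positive Ricci curvature and non-negative sectional curvature, on the boundary of $\CP^2\times D^3$.

Finally, the dimension in Corollary \ref{obstruction}(1) cannot be raised in general. Normalize $k_{FS}$ by $\operatorname{Ric}=3k_{FS}$, and consider
\[
g^+=dr^2+\sinh^2r\;k_{FS}+L^2\cosh^2r\;d\vartheta^2,\qquad \vartheta\in\R/2\pi\mathbb Z .
\]
For every $L$, the completion of this metric is a singular CCE space with gap $\frac14$ that fills $(\CP^2\times S^1,[k_{FS}+L^2d\vartheta^2])$. Its singular set is the circle $r=0$, which has dimension $n-4=1$. Any general existence theory for classes of positive Yamabe type in dimension $d\ge5$ must therefore allow singular sets of positive $(d-5)$-dimensional measure, and must allow fill-ins that are not orbifolds.

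\end{document}
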